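\documentclass{article}
\usepackage[a4paper,top=2cm,bottom=2cm,left=3cm,right=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{algorithm,algpseudocode,enumitem}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\exc}{exc}
\DeclareMathOperator{\dev}{dev}
\DeclareMathOperator{\len}{length}
\DeclareMathOperator{\sinc}{sinc}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\calT}{\mathcal{T}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\one}{\mathbf{1}}
\newcommand*\dd{\mathop{}\!\mathrm{d}}

\title{Optimal Approximation of Euclidean Distances by Edge Paths in Planar Tilings}
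\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A path that has to follow the edges of a tiling is in general longer than the straight segment between its endpoints. For the pinwheel tiling, the excess length is $o(D)$ at distance $D$, but the known rates are very slow. It has remained open how small the excess can be for tiles of uniformly bounded size and shape.

We prove that the optimal order is $\sqrt{D}$. If all tiles have area at least one and bounded diameter, then most pairs of points in every large disk of radius $D$ have an excess of at least $c\sqrt{D}$. The tiles may be curved and need not be convex. The proof combines an obstruction to shallow crossings with a velocity averaging estimate. Conversely, we construct one shape-regular, quasi-uniform triangulation of the plane in which any two vertices at distance $D$ are joined by an edge path of length at most $D + C\sqrt{D}$.
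\end{abstract}

\section{Introduction}
Let $L \ge 1$, and let $\Gamma \subset \R^2$ be the union of the tile boundaries of a tiling whose tiles have area at least one and diameter at most $L$. For $p, q \in \Gamma$, we consider the shortest path problem
\begin{gather}\label{eq:p}
d_\Gamma(p,q) \coloneqq \inf\{\len(\gamma) \,|\, \gamma \text{ is a path in } \Gamma \text{ from } p \text{ to } q\}
\tag{P}
\end{gather}
and ask how slowly the \emph{excess} $d_\Gamma(p,q) - |p-q|$ can grow with $D = |p-q|$. The question matters whenever a curve is confined to the edges of a mesh that is chosen before the curve is known. An example is the cohesive finite element model of fracture, where the energy of a crack depends on its length and the bulk elements must be well shaped \cite{gvp}.

If the edges are straight and have finitely many directions, the excess grows linearly. Radin and Sadun \cite{radinsadun} proved that it is $o(D)$ for the pinwheel tiling \cite{radin}, without giving a rate. Ganguly, Vavasis, and Papoulia \cite{gvp} turned this property into a mesh generator and introduced the \emph{path deviation ratio} to compare meshes. Cai, Chen, Du, Filtser, Pettie, and Skora \cite{cai} obtained the bound $O(D/(\log\log D)^c)$ for the pinwheel tiling. Pach and Tardos \cite{pachtardos} recently gave a different approximation of the Euclidean metric with a logarithmic error term, based on partitions into fat convex pieces.

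More is possible if the lengths of the edges are not tied to a tiling. The approximation of the Euclidean metric by such graphs goes back to Pach, Pollack, and Spencer \cite{pps}; see also \cite{benjamini}. Burago and Ivanov \cite{buragoivanov} achieve a bounded additive error with freely assigned edge lengths. A hierarchy of \emph{highways} gives a polynomial additive error for a weighted square grid \cite{cai} and for an unweighted graph \cite{pachtardos}. One may also keep Euclidean lengths and give up the control of the cells. Aldous and Kendall \cite{aldouskendall} obtain a logarithmic mean excess from Poisson lines, which produce arbitrarily small cells. For networks of bounded length per unit area, they prove a lower bound of the order of the square root of a logarithm.

None of these results determines the answer for \eqref{eq:p}. As far as we know, neither a tiling with excess $O(D^{1-c})$ nor a general lower bound of order $D^c$ was available for any $c>0$.

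\subsection{Contribution}
We show that the optimal order of the excess in \eqref{eq:p} is exactly $\sqrt{D}$. Theorem~\ref{thm:lower} holds for every tiling as above. It says that, in any disk of radius $D$, the proportion of pairs with excess less than $E \ge 1$ is at most $C(E^2/D)^{1/8}$. In particular, no such tiling has a bounded or polylogarithmic excess. Theorem~\ref{thm:upper} provides a single conforming, shape-regular, quasi-uniform triangulation whose excess is $O(\sqrt D)$ for all pairs of vertices and at all scales. As a consequence, the best possible path deviation ratio at length $l$ and mesh size $h$ is $1 + \Theta(\sqrt{h/l})$.

The exponent comes from the cost of crossings. Two almost straight edge paths cannot cross at a small angle, because no tile fits into the tip of the wedge between them. One of them has to make a detour of order one. If the excess is at most $E$ for many pairs, then a typical path meets paths of a nearby direction once per length of order $E$. It thus pays for about $D/E$ crossings, which forces $E \gtrsim D/E$. The difficulty is that the paths may bend in order to gather many crossings in a few places, so that one detour pays for all of them. We exclude this with a velocity averaging estimate. The splitting used in its proof comes from kinetic theory \cite{glps,dlm}.

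Our construction follows the idea of hierarchical highways with trimmed conflicts from \cite{cai}. We choose their densities to match the lower bound and realize them as straight edges of a well-shaped triangulation. Moving grid vertices away from a prescribed curve before cutting along it is a classical device in mesh generation \cite{beg}. We do not optimize the constants or the exponent $1/8$, and we do not determine the rate of the pinwheel tiling itself.

\subsection{Structure of the remainder}
Section~\ref{sec:notation} fixes the notation and the class of tilings. The lower bound is proved in Section~\ref{sec:lower}. Section~\ref{sec:algorithm} describes the construction, and Section~\ref{sec:analysis} estimates its shortest paths. Two elementary lemmas are deferred to Appendix~\ref{sec:appendix}.

\section{Notation}\label{sec:notation}
We write $|A|$ for the Lebesgue measure of a set $A$ and $|\sigma|$ for the length of a segment $\sigma$. The open disk with center $p$ and radius $r$ is $B(p,r)$, and $u^\perp$ is the rotation of $u \in \R^2$ by $\pi/2$. Directions of lines are taken modulo $\pi$. The letters $c$ and $C$ denote positive constants that may change from line to line. They depend only on $L$ in Section~\ref{sec:lower} and are absolute in Sections~\ref{sec:algorithm} and~\ref{sec:analysis}, unless stated otherwise.

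\begin{assumption}[Uniformly bounded cells]\label{ass:cells}
The set $\Gamma \subset \R^2$ is closed and has empty interior. Every connected component of $\R^2 \setminus \Gamma$, called a \emph{cell}, has area at least $1$ and diameter at most $L$.
\end{assumption}
The pinwheel tiling and all shape-regular, quasi-uniform triangulations satisfy Assumption~\ref{ass:cells} after a dilation. In order to speak about typical pairs, we extend the excess to points outside of $\Gamma$.

\begin{definition}[Excess]
For $p,q \in \R^2$, let $\exc(p,q)$ be the infimum of
\[ |p-p'| + d_\Gamma(p',q') + |q'-q| - |p-q| \]
over all $p' \in \Gamma \cap B(p,2L)$ and $q' \in \Gamma \cap B(q,2L)$.
\end{definition}
Every point lies within distance $L$ of $\Gamma$. If $p',q' \in \Gamma$ lie within distance $L$ of $p$ and $q$, respectively, then
\begin{gather}\label{eq:snap}
d_\Gamma(p',q') - |p'-q'| \ge \exc(p,q) - 4L.
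\end{gather}

\section{Relation of Cell Geometry to Excess Length}\label{sec:lower}
Our first main result shows that an excess below the order $\sqrt{D}$ is exceptional.

\begin{theorem}\label{thm:lower}
Let Assumption~\ref{ass:cells} hold. For every disk $B$ of radius $D > 0$ and every $E \ge 1$,
\[ \big|\{(p,q) \in B \times B \,|\, \exc(p,q) < E\}\big| \le C \left(\frac{E^2}{D}\right)^{1/8} D^4. \]
\end{theorem}
We first prove the estimate for a narrow sector of directions and endpoints on two fixed vertical lines. To this end, we fix $\alpha, \kappa \in (0,1/2]$, depending only on $L$, such that
\begin{gather}\label{eq:alpha_kappa}
2(L+2)\Big(8\kappa + \alpha(L+2) + 6\sqrt{\kappa(L+3)}\Big) < 1.
\end{gather}

\begin{proposition}\label{prp:sector}
Let Assumption~\ref{ass:cells} hold, and let $\ell > 0$ and $E \ge 1$. Then the set
\[ G \coloneqq \big\{(s,t) \in (0,\alpha) \times (0,\ell) \,\big|\, \exc\big((0,t),(\ell,t+s\ell)\big) < E\big\} \]
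satisfies $|G| \le C\ell\,(E^2/\ell)^{1/8}$.
\end{proposition}

\subsubsection*{Scales and paths}
For the proof of Proposition~\ref{prp:sector}, we set
\[ \beta \coloneqq (E^2/\ell)^{1/8}, \qquad r \coloneqq E\beta^{-6}, \qquad w \coloneqq 10r/\beta, \qquad \delta \coloneqq \sqrt{\ell E}. \]
Since $|G| \le \alpha\ell$, we may assume that $\beta$ is smaller than any given constant that depends only on $L$. From $E \ge 1$, we obtain
\begin{gather}\label{eq:scales}
\ell \ge \beta^{-8}, \qquad \beta^{-6} \le r \le \beta^2\ell, \qquad w \le wE = 10\beta\ell, \qquad \delta \le \beta^4\ell, \qquad E \le \ell.
\end{gather}

For $(s,t) \in G$, we choose a path $\gamma$ from $p = (0,t)$ to $q = (\ell,t+s\ell)$ of length less than $|p-q|+E$. It consists of a segment shorter than $2L$, a path in $\Gamma$, and another segment shorter than $2L$. A given middle part is admissible for an open set of parameters, and countably many of these sets cover $G$. We can therefore make the choice such that all functions below are measurable.

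We parametrize $\gamma$ by arc length and put $u \coloneqq (1,s)/\sqrt{1+s^2}$. The \emph{defect} of a subpath is the integral of $1 - \dot\gamma \cdot u \ge 0$ over it. The defect of $\gamma$ is less than $E$. For $x \in [0,\ell]$, let $\tau(x)$ be the first time at which $\gamma$ has abscissa $x$. We write $\gamma(\tau(x)) = (x,f_{s,t}(x))$ and denote the defect of $\gamma|_{[0,\tau(x)]}$ by $M_{s,t}(x)$. Because $\tau$ is increasing, Lemma~\ref{lem:defect} gives
\begin{gather}\label{eq:variation}
\operatorname{Var}_{[0,\ell]}\big(x \mapsto f_{s,t}(x) - sx\big) \le 5\delta
\quad\text{and}\quad
|f_{s,t}(x) - t - sx| \le 5\delta.
\end{gather}

Let $X \coloneqq [\ell/4,3\ell/4]$. For $x \in X$, the subpath from $\tau(x-w)$ to $\tau(x+w)$ lies in $\Gamma$, since $w \le \ell/8$ and $2L < \ell/8$. We call $(s,t) \in G$ \emph{calm at $x$} if this subpath has defect at most $\kappa$, that is, if $M_{s,t}(x+w) - M_{s,t}(x-w) \le \kappa$. The function $M_{s,t}$ is nondecreasing with values in $[0,E]$. Markov's inequality and \eqref{eq:scales} thus yield
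\begin{gather}\label{eq:not_calm}
\big|\{x \in X \,|\, (s,t) \text{ is not calm at } x\}\big| \le 2wE/\kappa \le C\beta\ell.
\end{gather}

\subsubsection*{Crossings and averages}
Two lemmas are needed. The first one says that calm paths which pass close to each other have almost the same slope. It is the only place where the size of the cells enters.

\begin{lemma}\label{lem:crossing}
Let $(s,t), (s',t') \in G$ be calm at $x \in X$, and let $|f_{s,t}(x) - f_{s',t'}(x)| \le 4r$. Then $|s-s'| < \beta$.
\end{lemma}
\begin{proof}
Suppose that $s' - s \ge \beta$. We abbreviate $f \coloneqq f_{s,t}$, $\tilde f \coloneqq f_{s',t'}$, and $g \coloneqq \tilde f - f$. Let $\sigma, \tilde\sigma \subset \Gamma$ be the two subpaths from the definition of calmness. For $a,b \in [x-w,x+w]$, Lemma~\ref{lem:defect} implies
\begin{gather}\label{eq:gap}
\big|g(b) - g(a) - (s'-s)(b-a)\big| \le 6\sqrt{\kappa(\kappa + |b-a|)}.
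\end{gather}

\textbf{The region between the paths.}
Let $S \coloneqq (x-w,x+w) \times \R$ and $(a,y) \in \sigma \cap S$. This point is joined to $(a,f(a))$ by a subpath of $\sigma$, whose length is at most $2\kappa$ by Lemma~\ref{lem:defect}. Hence $|y - f(a)| \le 2\kappa$.

Since $\sigma$ crosses the strip, the points far above it and the points far below it lie in two different components of $S \setminus \sigma$. By following a vertical ray, we see that $(a,y) \in S$ belongs to the upper component if $y > f(a) + 2\kappa$, and to the lower one if $y < f(a) - 2\kappa$. The same holds for $\tilde\sigma$ and $\tilde f$. Let $W$ be the intersection of the upper component for $\sigma$ and the lower component for $\tilde\sigma$. Then $W$ is open, and for $(a,y) \in S$ we have
\begin{gather}\label{eq:wedge}
f(a) + 2\kappa < y < \tilde f(a) - 2\kappa
\enskip\Longrightarrow\enskip (a,y) \in W \enskip\Longrightarrow\enskip
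f(a) - 2\kappa \le y \le \tilde f(a) + 2\kappa.
\end{gather}

\textbf{A cell in the tip of the wedge.}
We have $\beta w/2 = 5r$. Moreover, $6\sqrt{\kappa(\kappa + w/2)} \le r/2$, because $r \ge \beta^{-6}$ and $\beta$ is small. It follows from \eqref{eq:gap} and $|g(x)| \le 4r$ that
\[ g(x-w/2) \le -r/2 < 4\kappa < r/2 \le g(x+w/2). \]
By passing through $[x-w/2,x+w/2]$ in steps of length at most one, we find points $a,b$ of this interval with $|a-b| \le 1$ and $g(a) \le 4\kappa < g(b)$.

By \eqref{eq:wedge}, the open set $W$ contains a point with abscissa $b$. Since $\Gamma$ has empty interior, $W$ also contains a point $z \notin \Gamma$ whose abscissa differs from $b$ by at most one. Let $Z$ be the cell of $z$. Its abscissae differ from $a$ by at most $L+2 < w/2$, so that $Z \subset S$. As $Z$ is connected and disjoint from $\sigma \cup \tilde\sigma$, we obtain $Z \subset W$. By \eqref{eq:gap} and \eqref{eq:wedge}, every vertical section of $Z$ has measure at most $8\kappa + \alpha(L+2) + 6\sqrt{\kappa(L+3)}$. Now \eqref{eq:alpha_kappa} gives $|Z| < 1$, which contradicts Assumption~\ref{ass:cells}.
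\end{proof}

A single path may deviate from its line by about $\delta$, which can be much larger than $r$. The second lemma shows that, after an average over the slopes, the paths and the lines nevertheless have almost the same density on the scale $r$.

For $\lambda > 0$, let $b_\lambda \coloneqq (2\lambda)^{-1}\one_{[-\lambda,\lambda]}$ and $\psi_\lambda \coloneqq b_\lambda * b_\lambda$. For an interval $I \subset (0,\alpha)$ and $(x,y) \in X \times \R$, we define
\begin{align*}
\rho_I(x,y) &\coloneqq \int_{G \cap (I \times \R)} \psi_r\big(y - f_{s,t}(x)\big) \dd s \dd t, &
\rho_I^0(x,y) &\coloneqq \int_{G \cap (I \times \R)} \psi_r(y - t - sx) \dd s \dd t.
\end{align*}
By \eqref{eq:scales} and \eqref{eq:variation}, both functions vanish outside of $Q \coloneqq X \times [-\ell,3\ell]$, and $|Q| = 2\ell^2$.

\begin{lemma}\label{lem:averaging}
For every interval $I \subset (0,\alpha)$, we have $\|\rho_I - \rho_I^0\|_{L^1(Q)} \le C\ell^2 (E/r)^{1/3}$.
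\end{lemma}
\begin{proof}
All convolutions in this proof act on the variable $y$.

\textbf{A primitive of the difference.}
Let $k_{s,t}(x) \coloneqq f_{s,t}(x) - t - sx$ for $x \in X$, and let $k_{s,t} \coloneqq 0$ on $\R \setminus X$. By \eqref{eq:variation}, we have $|k_{s,t}| \le 5\delta$, and the variation of $k_{s,t}$ on $\R$ is at most $15\delta$. With $G_s \coloneqq \{t \,|\, (s,t) \in G\}$, we define on $\R^2$
\[ \varphi_s(x,y) \coloneqq \int_{G_s} \Big(\one_{\{t + sx + k_{s,t}(x) < y\}} - \one_{\{t + sx < y\}}\Big) \dd t. \]
Then $\rho_I - \rho_I^0 = \int_I \partial_y \psi_r * \varphi_s \dd s$ on $Q$. We claim that, for all $h \in \R$,
\begin{gather}\label{eq:phi}
\|\varphi_s\|_{L^\infty} \le 10\delta, \qquad
|\partial_y\varphi_s|(\R^2) \le \ell^2, \qquad
\|\varphi_s(\cdot + h,\cdot + sh) - \varphi_s\|_{L^1} \le 15\delta\ell|h|.
\end{gather}
The first bound holds because the integrand vanishes unless $|t + sx - y| \le 5\delta$. The second one holds because the $y$-derivative of the integrand is a difference of two Dirac measures for $x \in X$ and is zero otherwise. The norm in the third one is at most $\int_{G_s} \|k_{s,t}(\cdot + h) - k_{s,t}\|_{L^1(\R)} \dd t$, which proves the claim.

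\textbf{Dyadic decomposition.}
For $\lambda > 0$, let $g_s \coloneqq \partial_y(b_\lambda + b_{2\lambda}) * \varphi_s$ and
\[ F_\lambda \coloneqq \int_I \partial_y(\psi_\lambda - \psi_{2\lambda}) * \varphi_s \dd s = (b_\lambda - b_{2\lambda}) * \int_I g_s \dd s. \]
Since $|\partial_y\psi_\lambda * \varphi_s| \le C\delta/\lambda$ tends to zero as $\lambda \to \infty$, we have $\rho_I - \rho_I^0 = \sum_{i \ge 0} F_{2^i r}$ on $Q$. It thus suffices to prove
\begin{gather}\label{eq:dyadic}
\|F_\lambda\|_{L^1(Q)} \le C\ell^2 (E/\lambda)^{1/3}.
\end{gather}
The measure $\partial_y b_\lambda$ has total mass $1/\lambda$. Hence \eqref{eq:phi} gives $\|g_s\|_{L^\infty} \le C\delta/\lambda$ and $\|g_s\|_{L^1} \le 2\ell^2$, and therefore $\|g_s\|_{L^2}^2 \le C\ell^2\delta/\lambda$. For $T > 0$, we average along the slope $s$ by setting
\[ \bar g_s(x,y) \coloneqq \int_\R b_T(h)\, g_s(x+h,y+sh) \dd h. \]
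The third bound in \eqref{eq:phi} implies
\begin{gather}\label{eq:l1part}
\|g_s - \bar g_s\|_{L^1} \le CT\delta\ell/\lambda.
\end{gather}

\textbf{Orthogonality of different slopes.}
Let $\bar F_\lambda \coloneqq (b_\lambda - b_{2\lambda}) * \int_I \bar g_s \dd s$ and $\sinc z \coloneqq z^{-1}\sin z$. The Fourier transform of $\bar F_\lambda$ at $(\xi,\eta)$ is
\[ \big(\sinc(\lambda\eta) - \sinc(2\lambda\eta)\big) \int_I \sinc\big(T(\xi + s\eta)\big)\, \widehat{g_s}(\xi,\eta) \dd s. \]
For $\eta \ne 0$, we have
\[ |\sinc(\lambda\eta) - \sinc(2\lambda\eta)|^2 \le C\lambda|\eta|
\quad\text{and}\quad
\int_\R \sinc^2\big(T(\xi + s\eta)\big) \dd s = \frac{\pi}{T|\eta|}. \]
The Cauchy--Schwarz inequality in $s$ and Plancherel's theorem yield
\[ \|\bar F_\lambda\|_{L^2}^2 \le C\frac{\lambda}{T} \int_I \|g_s\|_{L^2}^2 \dd s \le C\ell^2\frac{\delta}{T}. \]
Together with \eqref{eq:l1part} and $|Q| = 2\ell^2$, this gives
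\[ \|F_\lambda\|_{L^1(Q)} \le C\ell^2\left(\frac{T\delta}{\ell\lambda} + \sqrt{\frac{\delta}{T}}\right). \]
We choose $T \coloneqq \delta(\lambda/E)^{2/3}$. Because $\delta^2 = \ell E$, both terms in the parentheses equal $(E/\lambda)^{1/3}$, and \eqref{eq:dyadic} follows.
\end{proof}

It remains to combine the two lemmas.
\begin{proof}[Proof of Proposition~\ref{prp:sector}]
We divide $(0,\alpha)$ into at most $1/\beta$ consecutive intervals $I$ of length $\beta$, the last of which may be shorter. Then $\rho_I^0 \le \beta$. Let $\nu_I(x,y)$ be the part of the integral $\rho_I(x,y)$ that comes from parameters which are not calm at $x$.

Fix $(x,y) \in Q$. A parameter contributes to $\rho_I(x,y)$ only if $|f_{s,t}(x) - y| \le 2r$. By Lemma~\ref{lem:crossing}, the slopes of all contributing calm parameters lie in at most two of the intervals. For every other interval, $\rho_I(x,y) = \nu_I(x,y)$. Consequently,
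\[ \sum_I \rho_I^0 \le 2\beta + \sum_I |\rho_I - \rho_I^0| + \sum_I \nu_I \quad\text{on } Q. \]
We integrate over $Q$ and use Lemma~\ref{lem:averaging}, the identity $(E/r)^{1/3} = \beta^2$, and \eqref{eq:not_calm}. This gives
\[ \frac{\ell}{2}|G| \le 4\beta\ell^2 + \frac{1}{\beta}\, C\ell^2\beta^2 + C\beta\ell|G| \le C\beta\ell^2, \]
where the last step uses $|G| \le \ell$. Hence $|G| \le C\beta\ell$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Assumption~\ref{ass:cells} is invariant under rigid motions, and $C$ rotated copies of the sector of slopes $(0,\alpha)$ cover all oriented directions. We may thus assume $B = B(0,D)$ and count only pairs for which $\ell \coloneqq q_1 - p_1 > 0$ and $s \coloneqq (q_2 - p_2)/\ell \in (0,\alpha)$.

Fix $p_1$ and $q_1$, so that $\ell \le 2D$. The change of variables from $(s,p_2)$ to $(p_2,q_2)$ has Jacobian $\ell$, and the range of $p_2$ is covered by at most $4D/\ell$ intervals of length $\ell$. We apply Proposition~\ref{prp:sector} to the corresponding translates of $\Gamma$. The set of $(p_2,q_2)$ with $\exc(p,q) < E$ then has measure at most
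\[ \frac{4D}{\ell} \cdot \ell \cdot C\ell\left(\frac{E^2}{\ell}\right)^{1/8} = CDE^{1/4}\ell^{7/8} \le CD^2\left(\frac{E^2}{D}\right)^{1/8}. \]
Integration over $p_1, q_1 \in [-D,D]$ finishes the proof.
\end{proof}

\begin{corollary}\label{cor:worst}
Let Assumption~\ref{ass:cells} hold. For every $D \ge C$, there are $p,q \in \Gamma$ with $D \le |p-q| \le 3D$ and $d_\Gamma(p,q) \ge |p-q| + c\sqrt{D}$. If $\Gamma$ is the union of the edges of a triangulation, then $p$ and $q$ can be chosen as vertices.
\end{corollary}
\begin{proof}
A fixed positive proportion of the pairs in a disk of radius $D$ have distance at least $3D/2$. By Theorem~\ref{thm:lower} with $E = 2c\sqrt D$ and small $c$, one of them has excess at least $E$. We move both points by at most $L$ to $\Gamma$, or to vertices, and apply \eqref{eq:snap}.
\end{proof}

\section{Highway Triangulation Algorithm}\label{sec:algorithm}
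Our second main result shows that Corollary~\ref{cor:worst} is sharp, even among finite element meshes.

\begin{theorem}\label{thm:upper}
There is a conforming triangulation of $\R^2$ whose triangles have diameter at most $6/5$ and area at least $c$, and whose union of edges $\Gamma$ satisfies
\[ d_\Gamma(p,q) \le |p-q| + C\sqrt{|p-q|} \quad\text{for all vertices } p, q. \]
\end{theorem}
The bounds on diameter and area imply that all angles and edge lengths are bounded from below. The triangulation contains large parts of a hierarchy of straight lines. Level $j$ serves distances of order $16^j$. Its directions are about $2^{-j}$ apart, and its lines have a total length of order $4^{-j}$ per unit area. Following a slightly wrong direction and passing the crossings then both cost about $4^j$.

\begin{definition}[Highways]
For $j \ge 1$, let $V_j$ be the set of directions spanned by $(1,s)$ or $(s,1)$, where $s = m2^{-j}$ with $m$ odd and $|m| < 2^j$. Given an offset $t_v \in [0,8^j)$ for each $v \in V_j$, the \emph{highways of level $j$} with direction $v$ are the lines
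\[ \{y = sx + t_v + 8^j i\} \quad\text{or}\quad \{x = sy + t_v + 8^j i\}, \qquad i \in \Z, \]
respectively.
\end{definition}
The sets $V_j$ are pairwise disjoint. Neighboring parallel highways of level $j$ have a distance between $8^j/\sqrt2$ and $8^j$, and the union of all highways of level $j$ is invariant under $16^j\Z^2$. A comparison of angles with arc length on the boundary of $[-1,1]^2$ shows the following.
\begin{enumerate}[label=(D\arabic*)]
\item\label{itm:separated} Distinct directions in $V_1 \cup \dots \cup V_j$ enclose an angle of at least $2^{-j-1}$.
\item\label{itm:dense} The angle between consecutive directions of $V_j$ is at most $2^{1-j}$.
\end{enumerate}
Many highways through one small region would leave no room there for the lower levels. We choose the offsets such that this does not happen within a range of comparable levels.

\begin{lemma}\label{lem:offsets}
There are integers $k$, $n_0$ and offsets such that the following holds for all $n \ge n_0$.
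\begin{enumerate}[label=(\alph*)]
\item\label{itm:small} Every disk of radius $2^n$ meets at most $k$ highways with level in $[n,7n]$.
\item\label{itm:large} For every arc of directions of length $2^{-0.3n}$, every disk of radius $2^{2.2n}$ meets at most $k$ highways with level in $[n,7n]$ and direction in this arc.
\end{enumerate}
\end{lemma}
\begin{proof}
We choose the offsets independently and uniformly. Let $(\rho,a)$ be $(2^n,\pi)$ or $(2^{2.2n},2^{-0.3n})$, so that $\rho a \le C2^{1.9n}$. The highways with level in $[n,7n]$ are invariant under $16^{7n}\Z^2$. It therefore suffices to test the disks of radius $2\rho$ around the $2^{56n}$ integer points of a period cell against at most $C2^n$ arcs of length at most $2a$.

Consider one test, and let $n$ be large. Each direction contributes at most one highway. For a direction of level $i$, this happens with probability at most $C\rho 8^{-i}$. By \ref{itm:separated}, the arc contains at most $Ca2^i$ directions of level $i \ge n$. The count is thus a sum of independent indicator variables with mean $\mu \le C\rho a4^{-n} \le C2^{-n/10}$, and it exceeds $k$ with probability at most $\mu^k$. For $k = 600$, the probability that some test for $n$ fails is at most $C2^{-3n}$. The sum over $n \ge n_0$ is less than one if $n_0$ is large.
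\end{proof}

We fix these offsets, put $K \coloneqq 8k+3$, and fix a lowest level $j_0 \ge \max\{n_0,10\}$. It is an absolute constant, which we take large enough for the finitely many comparisons of exponentials in Section~\ref{sec:analysis}. Algorithm~\ref{alg:highways} processes the levels from the top down and retains a part $A_H$ of each highway $H$.

\begin{algorithm}[ht]
\caption{Triangulation from trimmed highways}\label{alg:highways}
\textbf{Input:} Offsets from Lemma~\ref{lem:offsets}, highest level $N \ge j_0$.
\begin{algorithmic}[1]
\For{$j = N, N-1, \ldots, j_0$}
\For{every highway $H$ of level $j$}
\State $A_H \gets \{z \in H \,|\, \dist(z,H') \ge 10 \text{ for all } H' \ne H \text{ with level in } [j,2j]\}$\label{ln:near}
\State $A_H \gets \{z \in A_H \,|\, \dist(z,A_{H'}) \ge 2^{j/3} \text{ for all } H' \text{ with level in } (2j,N]\}$\label{ln:far}
\EndFor
\EndFor
\State \textbf{return} the triangulation $\calT_N$ that Lemma~\ref{lem:mesh} provides for the sets $A_H$.
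\end{algorithmic}
\end{algorithm}

Since $2^{j_0/3} \ge 10$, any two of the sets $A_H$ have distance at least $10$. Hence Lemma~\ref{lem:mesh} applies, and the union $\Gamma_N$ of the edges of $\calT_N$ contains all $A_H$. Line~\ref{ln:near} resolves conflicts among comparable levels. Line~\ref{ln:far} prevents highways of very different levels from piling up.

\section{Route Analysis of Algorithm~\ref{alg:highways}}\label{sec:analysis}
All constants in this section are independent of $N$. For $z \in \R^2$, let $\pi(z)$ be a nearest point of $\Gamma_N$, and put $d_N(z,z') \coloneqq d_{\Gamma_N}(\pi(z),\pi(z'))$. This function satisfies the triangle inequality. A segment of length $D$ meets at most $C(D+1)$ triangles, so that
\begin{gather}\label{eq:bypass}
d_N(z,z') \le C(|z-z'| + 1).
\end{gather}

We first collect the highways of much higher level that may interfere with level $j$ near a point $p$. Let $j_0 \le j \le N$ and $n \coloneqq \lceil 1.9j\rceil$. The set $\calO_j(p)$ of \emph{obstacles} consists of
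\begin{itemize}
\item the highways $H$ with level in $[n,13j]$ that meet $B(p,17^j)$, and
\item the highways $H$ with level in $(13j,N]$ for which $A_H$ meets $B(p,17^j)$.
\end{itemize}

\begin{lemma}\label{lem:obstacles}
Every arc of length $2^{-0.3n}$ contains the directions of at most $2k$ obstacles. In particular, $\calO_j(p)$ has at most $C2^{0.57j}$ elements.
\end{lemma}
\begin{proof}
We have $13j \le 7n$ and $17^j \le 2^{2.2n}$. By Lemma~\ref{lem:offsets}\,\ref{itm:large}, at most $k$ obstacles of the first kind have a direction in the arc. If there are obstacles of the second kind, let $i > 13j$ be their lowest level. The diameter of $B(p,17^j)$ is less than $2^{i/3}$, so Line~\ref{ln:far} implies that all of them have level at most $2i$. By Lemma~\ref{lem:offsets}\,\ref{itm:small}, there are at most $k$ of them. The second claim follows by covering all directions with $C2^{0.3n}$ arcs.
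\end{proof}

Next, we bound the cost of the gaps in a highway that is not almost parallel to an obstacle.

\begin{lemma}\label{lem:segment}
Let $H$ be a highway of level $j \in [j_0,N]$ that encloses an angle of at least $2^{-j-2}$ with every element of $\calO_j(p)$. Let $\sigma \subset H \cap B(p,17^j/2)$ be a segment with endpoints $z$, $z'$. Then
\[ d_N(z,z') \le |\sigma| + C\big(4^{-j}|\sigma| + 4^j\big). \]
\end{lemma}
\begin{proof}
Suppose that $\sigma \setminus A_H$ is covered by finitely many open intervals $I \subset H$. We follow $\sigma$ outside of their union and apply \eqref{eq:bypass} to each component of the union. This gives $d_N(z,z') \le |\sigma| + C\sum_I(|I|+1)$.

By Lines~\ref{ln:near} and~\ref{ln:far}, a point of $\sigma \setminus A_H$ has distance less than $10$ from another highway with level in $[j,n)$, or distance less than $2^{j/3}$ from an obstacle. We cover these two sets separately.

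\textbf{Levels below $n$.}
Highways parallel to $H$ are too far away to contribute. Let $v \in V_i$ with $j \le i < n$ enclose an angle $\vartheta \in (0,\pi/2]$ with $H$. At most $C(1 + |\sigma|\vartheta 8^{-i})$ highways with direction $v$ come within distance $10$ of $\sigma$, and each of them removes an interval of length at most $C/\vartheta$. Their contribution to $\sum_I(|I|+1)$ is at most $C(1/\vartheta + |\sigma|8^{-i})$. By \ref{itm:separated}, the sum of $1/\vartheta$ over $v \in V_i$ is at most $Ci2^i$. The total contribution is therefore at most
\[ C\sum_{j \le i < n}\big(i2^i + |\sigma|4^{-i}\big) \le C\big(4^j + 4^{-j}|\sigma|\big). \]

\textbf{Obstacles.}
By the assumption on the angles, each obstacle removes an interval of length at most $C2^{j/3}2^j$. By Lemma~\ref{lem:obstacles}, their total contribution is at most $C2^{0.57j}2^{4j/3} \le C4^j$.
\end{proof}

We now join two vertices by a route that ascends through the levels and descends again.

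\begin{proposition}\label{prp:route}
Let $p$, $q$ be vertices of $\calT_N$ with $D \coloneqq |p-q| \le 16^N$. Then $d_N(p,q) \le D + C\sqrt D$.
\end{proposition}
\begin{proof}
Let $p \ne q$, so that $D \ge c$. Let $J$ be the largest integer with $32K \cdot 16^J \le D$. Then $J \le N$. If $J \le j_0$, then $D \le C$, and the claim follows from \eqref{eq:bypass}. Assume $J > j_0$ and put $u \coloneqq (q-p)/D$.

\textbf{Choice of the directions.}
Let $j_0 \le j \le J$. By \ref{itm:dense}, at least $4k+1$ directions of $V_j$ have a signed angle with $u$ in $(-1)^j[2^{-j},K2^{-j}]$. Because $j_0$ is large, $2(K+1)2^{-j} \le 2^{-0.3\lceil 1.9j\rceil}$. By Lemma~\ref{lem:obstacles}, at most $4k$ elements of $\calO_j(p) \cup \calO_j(q)$ enclose an angle of at most $(K+1)2^{-j}$ with $u$. By \ref{itm:separated}, each of them encloses an angle of less than $2^{-j-2}$ with at most one direction of $V_j$.

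Hence one of our $4k+1$ directions encloses an angle of at least $2^{-j-2}$ with all these obstacles, and also with all the others. We represent it by a unit vector $v_j$ with $v_j \cdot u > 0$. Consecutive vectors $v_j$, $v_{j+1}$ lie on opposite sides of $u$ and enclose an angle in $[2^{-j},\pi/2]$.

\textbf{Ascent from both ends.}
We choose points $p_{j_0}$ and $q_{j_0}$ on highways with direction $v_{j_0}$, within distance $8^{j_0}$ of $p$ and $q$, respectively. A ray with direction $\pm v_j$ meets a highway with direction $v_{j+1}$ after a length of at most $8^{j+1}/\sin(2^{-j}) \le 16^{j+1}$. We can thus define
\[ p_{j+1} \coloneqq p_j + a_jv_j, \qquad q_{j+1} \coloneqq q_j - b_jv_j, \qquad 0 \le a_j, b_j \le 16^{j+1}, \]
such that $p_j$ and $q_j$ lie on highways with direction $v_j$ for all $j \le J$. Summation gives
\begin{gather}\label{eq:drift}
|p_j - p| \le 2 \cdot 16^j \quad\text{and}\quad |(p_j - p) \cdot u^\perp| \le 4K8^j,
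\end{gather}
and the same bounds hold for $q_j - q$.

\textbf{Connection at the top.}
Let $z \coloneqq q_{J-1} - p_J$. By \eqref{eq:drift} and the choice of $J$,
\[ z \cdot u \ge D/2 \quad\text{and}\quad |z \cdot u^\perp| \le 8K8^J \le 2^{-J}D/4. \]
The vector $z$ therefore encloses an angle of less than $2^{-J}$ with $u$. It follows that $z = av_J + bv_{J-1}$ with $a,b \ge 0$ and $a + b \le 2\,z \cdot u \le 4D$. We obtain the polygonal route
\[ p_{j_0},\ \ldots,\ p_J,\ p_J + av_J,\ q_{J-1},\ \ldots,\ q_{j_0}. \]
Each of its segments lies on a highway and is traversed in the direction of some $v_j$. Each $j$ occurs at most twice.

\textbf{Length of the route.}
Recall that $D < 512K \cdot 16^J$. A segment $\sigma$ with direction $v_j$ thus has length at most $C_116^j$ and lies in $B(p,C_116^j)$ or $B(q,C_116^j)$, where $C_1$ depends only on $K$. Because $j_0$ is large, $C_116^j \le 17^j/2$, and Lemma~\ref{lem:segment} applies. The $d_N$-distance between the endpoints of $\sigma$ is at most
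\[ |\sigma| + C4^j \le |\sigma|\, v_j \cdot u + |\sigma|K^24^{-j} + C4^j \le |\sigma|\, v_j \cdot u + C4^j. \]
The terms $|\sigma|\, v_j \cdot u$ add up to $(q_{j_0} - p_{j_0}) \cdot u \le D + C$. We use \eqref{eq:bypass} for the pairs $(p,p_{j_0})$ and $(q_{j_0},q)$ and conclude that
\[ d_N(p,q) \le D + C\sum_{j \le J}4^j \le D + C\sqrt D. \qedhere \]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
All triangulations $\calT_N$ belong to the family described before Lemma~\ref{lem:mesh}. Its members have the same combinatorial structure and depend on countably many parameters, each of which ranges over a compact set. Along a subsequence, all parameters converge to those of a member $\calT$ of the family.

Fix two vertices of $\calT$. For large $N$, Proposition~\ref{prp:route} joins the corresponding vertices of $\calT_N$ by an edge path of bounded length. Since the edge lengths are bounded from below, one combinatorial path occurs for infinitely many $N$. Its length in $\calT$ is the limit of its lengths in $\calT_N$ and therefore satisfies the claimed bound.
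\end{proof}

Finally, we express both theorems in terms of the path deviation ratio from \cite{gvp}. For a triangulation $\calT$ of the plane with union of edges $\Gamma$ and for $l > 0$, it is
\[ \dev_l(\calT) \coloneqq \sup\left\{\frac{d_\Gamma(p,q)}{|p-q|} \,\middle|\, p, q \text{ are vertices and } |p-q| \ge l\right\}. \]

\begin{corollary}
Let $a > 0$. If the triangles of $\calT$ have diameter at most $h$ and area at least $ah^2$, then
\[ \dev_l(\calT) \ge 1 + c(a)\sqrt{h/l} \quad\text{for all } l \ge C(a)h. \]
For an absolute constant $a > 0$ and every $h > 0$, there is such a triangulation with $\dev_l(\calT) \le 1 + C\sqrt{h/l}$ for all $l > 0$.
\end{corollary}
\begin{proof}
For the first claim, dilate $\calT$ by $1/(h\sqrt a)$ and apply Corollary~\ref{cor:worst} with $L = 1/\sqrt a$. For the second one, dilate the triangulation from Theorem~\ref{thm:upper} by $5h/6$.
\end{proof}

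\appendix
\section{Auxiliary Results}\label{sec:appendix}
\begin{lemma}\label{lem:defect}
Let $0 \le s \le 1/2$ and $u = (1,s)/\sqrt{1+s^2}$. Let $\gamma = (\gamma_1,\gamma_2)$ be a path, parametrized by arc length, with $\int(1 - \dot\gamma \cdot u) \le m$. If the abscissae of its endpoints differ by $\Delta \ge 0$, then
\[ \len(\gamma) \le 2(m+\Delta) \quad\text{and}\quad \int|\dot\gamma_2 - s\dot\gamma_1| \le 3\sqrt{m(m+\Delta)}. \]
\end{lemma}
\begin{proof}
The first bound follows from $\len(\gamma) \le m + \int\dot\gamma \cdot u \le m + \Delta + s\len(\gamma)$. Moreover,
\[ |\dot\gamma_2 - s\dot\gamma_1|^2 = (1+s^2)\big(1 - (\dot\gamma \cdot u)^2\big) \le \tfrac52(1 - \dot\gamma \cdot u). \]
By the Cauchy--Schwarz inequality, the integral in the claim is at most $\big(\tfrac52 m\len(\gamma)\big)^{1/2}$.
\end{proof}

We use the following family of triangulations. Start with the tiling by equilateral triangles of side length one, and move each vertex by at most $1/10$. On each edge of the result, select a point whose barycentric coordinates are at least $1/12$. In each triangle, select a point whose barycentric coordinates are at least $1/24$. Join this point to the three vertices and to the three selected edge points.

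The piecewise affine extension of the vertex displacement has Lipschitz constant at most $\frac{3}{10} \cdot \frac{2}{\sqrt3} < \frac12$. Hence the moved triangles triangulate the plane and have area at least $c$. Each of the six parts of a moved triangle has at least $1/288$ of its area. Every member of the family is therefore a conforming triangulation with diameters at most $6/5$ and areas at least $c$.

\begin{lemma}\label{lem:mesh}
Let $A_H \subset H$ be subsets of distinct lines $H$ such that $\dist(A_H,A_{H'}) \ge 10$ for $H \ne H'$. Then the edges of some triangulation in this family cover all $A_H$.
\end{lemma}
\begin{proof}
A vertex of the equilateral tiling lies within distance $2$ of at most one set $A_H$. If it does, and if its distance from $H$ is less than $1/10$, we move it perpendicularly to $H$ until this distance is $1/10$. All other vertices stay in place.

We call a moved triangle \emph{active for $H$} if it meets $A_H$. Its vertices then have distance at least $1/10$ from $H$. Thus $H$ crosses exactly two of its edges, at points with barycentric coordinates at least $1/12$. Active triangles that are equal or share an edge are active for the same line. We can therefore select these crossing points consistently, and we select midpoints on all remaining edges.

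In an active triangle, we select the midpoint of the two crossing points, whose barycentric coordinates are at least $1/24$. In all other triangles, we select the barycenter. The intersection of $H$ with any triangle that is active for $H$ is now a union of two edges, and these intersections cover $A_H$.
\end{proof}
\end{document}
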